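\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Calder\'on--Zygmund estimates for optimal maps]{Calder\'on--Zygmund estimates for optimal maps\\ with homogeneous costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study costs $h(y-x)$ on a convex body, where $h$ is homogeneous of degree $p>1$ and has positive definite Hessian away from the origin. We prove that the optimal map from a continuous positive density to an arbitrary measure is also optimal, up to a constant factor, for each cost $|y-x|^r$ with $p\le r<\infty$, and for some $r<p$. The admissible exponents are exactly those of the linearized problem, which is of $p'$-Laplace type. For the quadratic cost they are all $1<r<\infty$, so Brenier's polar factorization satisfies the same $L^r$-bounds as the Helmholtz decomposition. As an application, all moments of the edge lengths in the optimal random matching on the cube have the conjectured order.
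\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the displacement $Tx-x$ of an optimal transport map, measured in norms other than the one that the map minimizes. We first prove a local $L^\infty$-estimate, linear in the displacement, for optimal maps that preserve Lebesgue measure in a ball. From it we deduce that optimal maps satisfy the same Calder\'on--Zygmund estimates as the elliptic equation obtained by linearizing the transport problem. These estimates are global, and the target measure is arbitrary.

Throughout, $n\ge2$, $1<p<\infty$, and the cost is $h(y-x)$, where
\begin{equation}\label{eq:h}
\begin{gathered}
h\in C^2(\R^n\setminus\{0\})\text{ is positively homogeneous of degree }p,\\
D^2h\text{ is positive definite on }S^{n-1}.
\end{gathered}
\end{equation}
This includes the power costs and the class studied by Guti\'errez and Montanari \cite{GM1,GM2}. For $p\ge2$, and when the displacement $u=T-\id$ is small, their estimate for $h$-monotone maps reads
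\begin{equation}\label{eq:GM}
\sup_{B_{R/2}}|u|\le C\,R^{n/(n+p-1)}\Big(\fint_{B_R}|u|^{p-1}\Big)^{1/(n+p-1)}.
\end{equation}
Related bounds are due to Bouchitt\'e, Jimenez and Rajesh \cite{BJR} and to Goldman and Koch \cite{GK}. They rest on monotonicity, and they are not linear in $u$. They are a first step in the variational regularity theory of Goldman and Otto \cite{GO,GHO}, whose harmonic approximation was extended to costs of degree $p$ by Koch \cite{Ko}.

The closest earlier work is by Goldman, Koch and Trevisan \cite{GKT}. For $|y-x|^p$ with $p\ge2$ and $n\ge3$, they iterate the harmonic approximation and obtain a large-scale regularity theory with a logarithmic loss. As they report, D'Achille, Mattesini and Trevisan conjectured that every moment of the displacement in the optimal random matching has the order of the typical distance between points. In \cite{GKT} this is proved on the torus, up to powers of a logarithm.

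To describe our results, let $\Omega\subset\R^n$ be a compact convex set with nonempty interior. Let $m=\rho\,dx$ be a probability measure on $\Omega$ with $\rho$ continuous and positive. A coupling $\pi$ of two probability measures $\lambda,\mu$ on $\Omega$ is \emph{optimal} if it minimizes $\int h(y-x)\,d\pi$. We write $W_r$ for the Wasserstein distance of order $r$. Our main result, Theorem \ref{thm:main}, is that every optimal coupling satisfies
\begin{equation}\label{eq:main}
\Big(\int|y-x|^r\,d\pi\Big)^{1/r}\le C\,\big(W_r(\lambda,m)+W_r(\mu,m)\big)
\end{equation}
for $r_0<r<\infty$. Here $r_0<p$, and $C$ is independent of $\lambda$ and $\mu$. When $\lambda=m$, this says that a single map is optimal, up to a constant factor, for all these exponents.

If $h$ is a quadratic form, then $r_0=1$. Brenier's polar factorization \cite{Br} is a nonlinear version of the Helmholtz decomposition, and the latter is bounded in $L^r$ on convex domains for $1<r<\infty$ by a theorem of Geng and Shen \cite{GS}. Estimate \eqref{eq:main} extends that theorem to the polar factorization itself. It also gives the conjectured moment bounds for random matching on the cube, without loss, for all $p>1$ and $n\ge2$.

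The proof uses neither harmonic approximation nor H\"older estimates for gradients. Where both marginals are Lebesgue measure, the difference of the two Kantorovich potentials is a subsolution of an elliptic equation. This leads to a linear version of \eqref{eq:GM}. We then show that the displacement of any optimal coupling solves the linearized equation, with an error that can be absorbed in $L^r$.

Several ingredients come from elsewhere. The differential inequalities for the potentials are a form of McCann's displacement convexity \cite{Mc}. Using a Hopf--Lax increment in place of the gradient in Bochner's inequality is an idea from the analysis on Alexandrov spaces; see \cite{ZZ}, and \cite{ATV} for a related use in transport. The estimates for the linearized problem follow the methods of \cite{Iw,IS,CP,AM}. Calder\'on--Zygmund estimates above a variable microscopic scale are familiar in stochastic homogenization \cite{AD}.

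The paper is organized as follows. Section \ref{sec:prelim} collects consequences of monotonicity and introduces the linearized problem. Section \ref{sec:Linfty} proves the linear $L^\infty$-estimate, Theorem \ref{thm:Linfty}. It is applied in Section \ref{sec:lin} to obtain $L^r$-estimates for the linearized problem. Section \ref{sec:Lr} contains Theorem \ref{thm:equiv}, which shows that these estimates are equivalent to \eqref{eq:main}, and the main result. Section \ref{sec:appl} treats polar factorization and random matching, and Section \ref{sec:app} is an appendix with a real variable lemma.

\section{Preliminaries on optimal couplings}\label{sec:prelim}

We write $q=p/(p-1)$, $B_R=B_R(0)$, and $\|\cdot\|_r$ for the norm of $L^r(\Omega)$. If $B$ is a ball, $tB$ is the concentric ball with $t$ times the radius. Unless otherwise indicated, constants depend only on $n,h,\Omega,\rho$ and the exponent $r$. Put $\theta=|\Omega|/(\diam\Omega)^n$. By convexity, for $x\in\Omega$,
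\begin{equation}\label{eq:density}
\begin{aligned}
|\Omega\cap B_R(x)|&\ge\theta R^n&&\text{if }R\le\diam\Omega,\\
|\Omega\cap B_{tR}(x)|&\le t^n|\Omega\cap B_R(x)|&&\text{if }t\ge1.
\end{aligned}
\end{equation}
The function $h$ is $C^1$, strictly convex and comparable to $|z|^p$, and
\begin{equation}\label{eq:structure}
\begin{aligned}
(Dh(a)-Dh(b))\cdot(a-b)&\ge c\,(|a|+|b|)^{p-2}|a-b|^2,\\
|Dh(a)-Dh(b)|&\le C\,(|a|+|b|)^{p-2}|a-b|.
\end{aligned}
\end{equation}
Its Legendre transform $h^*$ satisfies \eqref{eq:h} and \eqref{eq:structure} with $q$ in place of $p$, and $Dh^*=(Dh)^{-1}$.

We say that a pair $(x,y)$ \emph{starts} at $x$, \emph{ends} at $y$ and has \emph{length} $|y-x|$. Given $\lambda$ and $\mu$, Kantorovich duality \cite[Theorem 5.10]{Vi} provides Lipschitz functions $\varphi,\psi$ on $\Omega$ with
\begin{equation}\label{eq:dual}
\psi(y)-\varphi(x)\le h(y-x)\qquad\text{for all }x,y.
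\end{equation}
A pair for which equality holds is a \emph{contact pair}. The potentials can be chosen so that the compact set $\Gamma$ of contact pairs projects onto $\Omega$ in both variables and contains the support of every optimal coupling. By \eqref{eq:dual}, $\Gamma$ is $h$-monotone:
\begin{equation}\label{eq:mono}
h(y-x)+h(y'-x')\le h(y-x')+h(y'-x)\qquad\text{for }(x,y),(x',y')\in\Gamma.
\end{equation}
If $(x,y)\in\Gamma$ and $\varphi$ is differentiable at the interior point $x$, then
\begin{equation}\label{eq:u}
y-x=u(x):=Dh^*(D\varphi(x)).
\end{equation}
The \emph{displacement} $u$ is thus defined Lebesgue a.e.\ in $\Omega$, even if $\lambda$ is singular. We set $u=0$ outside $\Omega$. Where $\lambda$ is absolutely continuous, $T=\id+u$ is the optimal map.

The first lemma is a version of the estimates in \cite{BJR,GM2,GK}.

\begin{lemma}\label{lm:mono}
There is $c_*=c_*(h)\in(0,1/8)$ with the following property. Let $(x,y),(x',y')\in\Gamma$, $\ell=|y-x|>0$ and $0<s\le c_*$.
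\begin{enumerate}
\item[(i)] If $|x'-x-s(y-x)|\le c_*s\ell$, then $|y'-x'|\ge c_*\ell$.
\item[(ii)] If $x'=y-s(y-x)$, then $|y'-x'|\ge c_*s\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity assume $\ell=1$, and put $a=y-x$, $a'=y'-x'$. If $c_*$ is small and $|\tau-sa|\le c_*s$, then
\[
h(a)-h(a-\tau)\ge Dh(a-\tau)\cdot\tau\ge c_1s,\qquad c_1=\tfrac p2\min_{S^{n-1}}h.
\]
If (i) fails, take $\tau=x'-x$. Then \eqref{eq:mono} gives $c_1s\le h(a'+\tau)-h(a')\le Cc_*^{p-1}s$. If (ii) fails, take $\tau=sa-a'$, so that $y'-x=a-\tau$. Then \eqref{eq:mono} gives $c_1s\le h(sa)\le Cc_*^{p-1}s$. Both are impossible for small $c_*$.
\end{proof}

Taking $s=c_*\min\{1,R/\ell\}$ in (i) and using \eqref{eq:density}, we get for every contact pair $(x,y)$ of length $\ell$ and every $R>0$
\begin{equation}\label{eq:crude}
\int_{B_R(x)}|u|\ge c\,\ell\,\min\{\ell,R\}^n.
\end{equation}

For $M\ge2$ and $x\in\Omega$, define the \emph{majorant}
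\[
d_{\Gamma,M}(x)=\max_{(z,y)\in\Gamma}\Big(|y-z|-\frac{|x-z|}M\Big).
\]
The function $d=d_{\Gamma,M}$ is nonnegative and $1/M$-Lipschitz, and
\begin{equation}\label{eq:majorant}
|y-x|\le\min\{d(x),2d(y)\}\qquad\text{for }(x,y)\in\Gamma.
\end{equation}
We call $(z,y)\in\Gamma$ a \emph{peak} if $|y-z|=d(z)>0$.

\begin{lemma}\label{lm:peaks}
Let $r\ge1$ and $0\le G\in L^1(\Omega)$. Suppose that for every peak $(z,y)$, with $\ell=|y-z|$ and $B=B_{M\ell}(z)$, we have $\ell^r|\Omega\cap B|\le\int_{\Omega\cap B}G$. Then $\int_\Omega d^r\le6^r5^n\int_\Omega G$.
\end{lemma}

\begin{proof}
If $d(x)>0$, a pair $(z,y)$ attaining the maximum at $x$ is a peak, since $d(z)\le d(x)+|x-z|/M=|y-z|$. Its ball contains $x$. By Vitali's lemma there are disjoint balls $B_i$ of this kind such that the $5B_i$ cover $\{d>0\}$. On $\Omega\cap5B_i$ we have $d\le6\ell_i$. Sum over $i$ and use \eqref{eq:density}.
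\end{proof}

We now introduce the linearized problem. For $F\in L^p(\Omega;\R^n)$ there is $\phi\in W^{1,q}(\Omega)$, unique up to a constant, such that
\begin{equation}\label{eq:lin}
\int_\Omega\rho\,Dh^*(D\phi)\cdot D\zeta=\int_\Omega F\cdot D\zeta\qquad\text{for all }\zeta\in W^{1,q}(\Omega).
\end{equation}
We put $V[F]=Dh^*(D\phi)$. This field is the unique minimizer of $\int h(V)\,dm$ among the fields with $\dv(\rho V-F)=0$. Here and below, divergences are taken in $\R^n$ after extension by zero, so they include the boundary condition. By \eqref{eq:structure}, the map $F\mapsto V[F]$ is continuous in $L^p$, and $\|V[F]\|_p\le C\|F\|_p$. We write $\mathcal D$ for the smooth vector fields with compact support in the interior of $\Omega$.

\begin{lemma}\label{lm:linearize}
Let $F\in\mathcal D$. For small $t>0$, let $\mu_t=(\rho-t\dv F)\,dx$, and let $u_t$ be the displacement of the optimal map from $m$ to $\mu_t$. Then $W_r(m,\mu_t)\le Ct\|F\|_r$ for $1\le r\le\infty$. As $t\to0$, $u_t/t\rightharpoonup V[F]$ in $L^p$, and
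\[
\int_Eh(u_t/t)\,dm\to\int_Eh(V[F])\,dm\qquad\text{for every measurable }E\subset\Omega.
\]
\end{lemma}

\begin{proof}
Let $\rho_s=\rho-st\dv F$ for $0\le s\le1$. If $G\in L^p$ and $\dv G=\dv F$, then $\rho_s$ solves the continuity equation with velocity $tG/\rho_s$. The superposition principle \cite[Theorem 8.2.1]{AGS} and Jensen's inequality give a coupling of $m$ and $\mu_t$ whose cost, for every convex $k\ge0$, is at most $\int_0^1\int k(tG/\rho_s)\rho_s\,dx\,ds$. The choice $G=F$ gives the bound for $W_r$. The choice $G=\rho V[F]$ gives
\begin{equation}\label{eq:limsup}
\limsup_{t\to0}\int h(u_t/t)\,dm\le\int h(V[F])\,dm.
\end{equation}
For smooth $\zeta$,
\[
t\int F\cdot D\zeta=\int\big(\zeta(x+u_t)-\zeta(x)\big)\,dm=\int u_t\cdot D\zeta\,dm+O(t^{\min\{p,2\}}).
\]
Hence any weak limit $V$ of $u_t/t$ satisfies $\dv(\rho V-F)=0$. By \eqref{eq:limsup} and uniqueness of the minimizer, $V=V[F]$. The last assertion follows from \eqref{eq:limsup} and lower semicontinuity on $E$ and on $\Omega\setminus E$.
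\end{proof}

\section{$L^\infty$-estimates for measure preserving optimal maps}\label{sec:Linfty}

This section is devoted to the following linear version of \eqref{eq:GM}, valid up to the boundary.

\begin{theorem}\label{thm:Linfty}
Let $B$ be a ball centered in $\Omega$. Suppose that on $\Omega\cap2B$ both $\lambda$ and $\mu$ equal the same positive multiple of Lebesgue measure. Then every contact pair $(x,y)$ with $x\in B$ satisfies
\[
|y-x|\le C\fint_{\Omega\cap2B}|u|,
\]
where $C$ depends only on $n$, $h$ and $\theta$.
\end{theorem}

We work in a local setting that will be used again in Section \ref{sec:Lr}.

\begin{definition}\label{def:balanced}
Let $K$ be a compact convex set containing the origin, and $K_R=K\cap B_R$. Let $R>\Lambda\ge1$ and suppose $|K_R|\ge\theta R^n$. A \emph{balanced configuration} on $K$, with radius $R$ and range $\Lambda$, consists of continuous functions $\varphi,\psi$ on $K$ satisfying \eqref{eq:dual}, and a finite measure $\gamma$ on $K\times K$ such that
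\begin{enumerate}
\item $\gamma$ is concentrated on contact pairs of length at most $\Lambda$;
\item both marginals of $\gamma$ coincide with Lebesgue measure on $K_R$.
\end{enumerate}
\end{definition}

In such a configuration, a dense set of points $x\in K_R$ has a contact partner $y$ with $|y-x|\le\Lambda$, and then $\varphi(x)-\varphi(x')\le h(y-x')-h(y-x)$ for all $x'$. It follows that $\varphi$, and likewise $\psi$, is Lipschitz on $K_R$ with constant $L=\max_{|z|\le\Lambda+1}|Dh(z)|$. Put
\[
u=Dh^*(D\varphi),\qquad v=Dh^*(D\psi)\qquad\text{in }K_R,
\]
and $u=v=0$ outside $K$. For $\gamma$-a.e.\ $(x,y)$ we have $y=x+u(x)$ if $x\in K_R$, and $x=y-v(y)$ if $y\in K_R$. In particular $|u|,|v|\le\Lambda$. Since $\varphi(x)=\psi(x+u(x))-h(u(x))$,
\begin{equation}\label{eq:w}
0\le w:=\varphi-\psi\le L|u|\qquad\text{a.e.\ in }K_{R-\Lambda}.
\end{equation}

\begin{lemma}\label{lm:sub}
In a balanced configuration,
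\[
\int_Ku\cdot D\zeta\le0\le\int_Kv\cdot D\zeta
\]
for every Lipschitz $\zeta\ge0$ on $K$ with compact support in $B_{R-\Lambda}$. The function $\zeta$ need not vanish on $\partial K$.
\end{lemma}

\begin{proof}
We prove the first inequality. The second follows by exchanging $x$ and $y$, with the cost $h(-z)$ and the potentials $-\psi,-\varphi$. By approximation we may assume that $\zeta$ is smooth in $\R^n$.

We first show that $T=\id+u$ is approximately differentiable a.e.\ in $K_R$, and that its differential has real nonnegative eigenvalues. At density points of $\{u=0\}$ the differential is the identity. For $j\ge1$, choose $h_j\in C^2(\R^n)$ with $h_j\ge h$ and $h_j=h$ outside $B_{1/j}$. Set
\[
\varphi_j(x)=\max_{y\in K}\big(\psi(y)-h_j(y-x)\big).
\]
This function is locally semiconvex, and it equals $\varphi$ a.e.\ on $E_j=\{|u|>1/j\}$. At a.e.\ $x\in E_j$ we have $D\varphi_j=D\varphi$, and $\varphi_j$ is twice differentiable by Alexandrov's theorem. Moreover $\varphi_j+h(Tx-\cdot)$ has a local minimum at $x$. Thus the approximate differential
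\[
DT=D^2h(u)^{-1}\big(D^2h(u)+D^2\varphi_j\big)
\]
is the product of a positive definite and a positive semidefinite matrix, as required.

Let $E\subset K_{R-\Lambda}$ be a Borel set of full measure on which these properties hold and $(x,Tx)$ is a contact pair. We use the area formula for approximately differentiable maps \cite[3.1.8 and 3.2.5]{Fe}. For Borel $A\subset E$,
\[
|A|=\gamma(A\times K)\le\gamma(K\times T(A))=|T(A)|\le\int_A\det DT.
\]
So $\det DT\ge1$ a.e. Let $T_s=\id+su$ with $0<s<1$. If $\alpha_i$ are the eigenvalues of $DT$, then
\[
\det DT_s=\prod_i(1-s+s\alpha_i)\ge\prod_i\alpha_i^s\ge1.
\]
The map $T_s$ is injective on $E$. Indeed, if $T_sx=T_sx'$, then
\[
Tx-x'=(1-s)u(x)+su(x'),\qquad Tx'-x=su(x)+(1-s)u(x').
\]
By \eqref{eq:mono} and strict convexity, $u(x)=u(x')$, and so $x=x'$. Finally $T_s(E)\subset K$, because $K$ is convex. Therefore
\[
\int_E\zeta(T_sx)\,dx\le\int_E\zeta(T_sx)\det DT_s\,dx\le\int_K\zeta=\int_E\zeta.
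\]
Differentiating at $s=0$ completes the proof.
\end{proof}

\begin{lemma}\label{lm:local}
Consider a balanced configuration with radius $R$ and range $\Lambda$. The constants below depend only on $n,h,\theta,\Lambda$, and on $N$ where indicated.
\begin{enumerate}
\item[(a)] If $R\ge8\Lambda$ and there is a contact pair $(0,y)$ with $|y|=1$, then
\[
\int_{K_R}|u|\ge cR^n.
\]
\item[(b)] If $N\ge1$, $R\ge8(\Lambda+N)$ and $|b|\le N$, then with $\kappa=1/\max\{p,2\}$,
\[
\int_{K_{R/2}}|u(x+b)-u(x)|\,dx\le C_NR^{n-\kappa}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq:dual}, $\varphi(y/2)\ge\psi(y)-h(y/2)$ and $\psi(y/2)\le\varphi(0)+h(y/2)$. Hence
\[
w(y/2)\ge h(y)-2h(y/2)\ge2k,\qquad\text{where }2k=(1-2^{1-p})\min_{S^{n-1}}h.
\]
On $\{w>k\}\cap K_{R/2}$, \eqref{eq:w} gives $|u|\ge k/L$, so that $c\le|D\varphi|+|D\psi|\le2L$. By \eqref{eq:structure} for $h^*$, on this set
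\[
(u-v)\cdot Dw\ge c|Dw|^2,\qquad|u-v|\le C|Dw|.
\]
Let $j\ge k$ and $\chi\in C^1_c(B_{R/2})$. Lemma \ref{lm:sub} with $\zeta=\chi^2(w-j)_+$ yields
\[
\int_K\chi^2|D(w-j)_+|^2\le C\int_K|D\chi|^2(w-j)_+^2.
\]
The convex set $K_{R/2}$ has volume at least $\theta(R/2)^n$. So it supports the scaled Sobolev inequality with a constant depending only on $n$ and $\theta$, by \cite[Lemmas 7.12 and 7.16]{GT}. These two inequalities are all that De Giorgi's iteration requires (see \cite[Section 7.1]{Gi}), and it gives
\[
k^2\le\sup_{K_{R/4}}(w-k)_+^2\le CR^{-n}\int_{K_{R/2}}(w-k)_+^2\le CR^{-n}\int_{K_{R/2}}|u|.
\]
In the last step we used $w^2\le L^2\Lambda|u|$.

(b) Let $U=K_{3R/4}$ and
\[
\chi(x)=\min\big\{1,(\dist(x,\R^n\setminus U)-N)_+\big\}.
\]
Since $U$ is convex, $|U\cap\{\chi<1\}|+\int|D\chi|\le C_NR^{n-1}$. On the support of $\chi$, the function
\[
w_b(x)=\varphi(x)+h(b)-\psi(x+b)
\]
satisfies $0\le w_b\le C_N$, by \eqref{eq:dual} and \eqref{eq:w}. Apply Lemma \ref{lm:sub} to $u$ with $\zeta=\chi w_b$, and to $v$ with $\zeta(\cdot-b)$. Writing $v_b=v(\cdot+b)$, we obtain
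\[
\int\chi\,(u-v_b)\cdot(Dh(u)-Dh(v_b))\le\int w_b\,|u-v_b|\,|D\chi|\le C_NR^{n-1}.
\]
By \eqref{eq:structure}, the integrand on the left is at least $c\chi|u-v_b|^{1/\kappa}$. H\"older's inequality then gives $\int_U|u-v_b|\le C_NR^{n-\kappa}$. Combining this with the same estimate for $b=0$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Linfty}]
Let $B=B_R(x_0)$. If $R>\diam\Omega$, then $u=0$ a.e., and the claim follows from \eqref{eq:crude}. Assume $R\le\diam\Omega$. Let $(z,y)\in\Gamma$ maximize $|y-z|\,(2R-|z-x_0|)_+^n$, and assume that the maximum is positive. Put $\ell=|y-z|$ and $2R'=2R-|z-x_0|$. Contact pairs starting in $B_{R'}(z)$ have length at most $2^n\ell$. We claim that
\begin{equation}\label{eq:claim}
\int_{B_{R'}(z)}|u|\ge c\,\ell\,(R')^n.
\end{equation}
This proves the theorem, because a contact pair starting in $B$ has length at most $\ell(2R'/R)^n$.

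Let $\Lambda=2^nc_*^{-2}$. If $R'\le16\Lambda\ell$, then \eqref{eq:claim} follows from \eqref{eq:crude}. Suppose $R'>16\Lambda\ell$, and consider a contact pair of length $\ell'>0$ ending in $B_{R'/2}(z)$. Lemma \ref{lm:mono}(ii), with $s=c_*\min\{1,R'/\ell'\}$, produces a contact pair starting in $B_{R'}(z)$ of length at least $c_*^2\min\{\ell',R'\}$. Hence $\ell'\le\Lambda\ell$.

Restrict an optimal coupling to the pairs with an endpoint in $B_{R'/2}(z)$. Make the change of variables $x\mapsto(x-z)/\ell$, divide the potentials by $\ell^p$, and normalize the density. The result is a balanced configuration with range $\Lambda$ and radius $R'/(2\ell)\ge8\Lambda$. Now Lemma \ref{lm:local}(a) gives \eqref{eq:claim}.
\end{proof}

\section{$L^r$-estimates for the linearized problem}\label{sec:lin}

The Calder\'on--Zygmund estimate for \eqref{eq:lin} is the inequality
\begin{equation}\label{eq:Pr}
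\|V[F]\|_r\le A\,\|F\|_r\qquad\text{for all }F\in\mathcal D.
\end{equation}
For the $q$-Laplacian in $\R^n$, and $r\ge p$, it is due to Iwaniec \cite{Iw}. We need it for an anisotropic Neumann problem in a convex body with no smoothness, so we include a proof. The underlying gradient bound, known for the $q$-Laplacian from \cite{BL}, comes here from Theorem \ref{thm:Linfty}.

\begin{theorem}\label{thm:lin}
There is $r_0\in[1,p)$ such that \eqref{eq:Pr} holds, with some $A=A(r,h,\Omega,\rho)$, for every $r_0<r<\infty$. If $h$ is a quadratic form, one can take $r_0=1$.
\end{theorem}

\begin{proof}
The case $r=p$ is the energy estimate. Let $V_1[\cdot]$ be the solution operator of \eqref{eq:lin} with $\rho$ replaced by $1$.

\emph{The gradient bound.} If $B$ is centered in $\Omega$ and $G\in L^p$ vanishes in $2B$, then
\begin{equation}\label{eq:Lip}
\|V_1[G]\|_{L^\infty(\Omega\cap B)}^p\le C\fint_{\Omega\cap2B}|V_1[G]|^p.
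\end{equation}
By continuity of $V_1$, it suffices to prove this for $G\in\mathcal D$. Use Lemma \ref{lm:linearize} with $\rho=1/|\Omega|$ and $F=G/|\Omega|$. Since $\mu_t=m$ in $2B$, Theorem \ref{thm:Linfty} applies to $u_t$. Dividing by $t$ and letting $t\to0$ gives \eqref{eq:Lip}.

\emph{The case $r>p$.} Let $V=V[F]$, and let $B$ be a ball centered at $x_0\in\Omega$. Then $V=V_1[G]$ with
\[
G=\Big(1-\frac\rho{\rho(x_0)}\Big)V+\frac F{\rho(x_0)}.
\]
Let $V_B=V_1[G\,\mathbf 1_{\Omega\setminus2B}]$ and $J=(V-V_B)\cdot(Dh(V)-Dh(V_B))\ge0$. In this paragraph $\|\cdot\|$ is the norm of $L^p(\Omega\cap2B)$. Testing the two equations with the difference of their solutions gives
\[
\int_\Omega J=\int_{\Omega\cap2B}G\cdot(Dh(V)-Dh(V_B))\le C\|G\|\,(\|V\|+\|V_B\|)^{p-1}.
\]
By \eqref{eq:structure}, $|V-V_B|^p\le\varepsilon|V|^p+C_\varepsilon J$ for each $\varepsilon>0$. Taking $\varepsilon=1$ yields $\|V_B\|\le C(\|V\|+\|G\|)$, and then
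\[
\|V-V_B\|^p\le\varepsilon\|V\|^p+C_\varepsilon\|G\|\,(\|V\|+\|G\|)^{p-1}.
\]
Since $\rho$ is uniformly continuous, for each $\eta>0$ there are $R_0$ and $C_\eta$ such that
\[
\|V-V_B\|^p\le\eta\|V\|^p+C_\eta\|F\|^p
\]
whenever $B$ has radius at most $R_0$. Also, by \eqref{eq:Lip},
\[
\|V_B\|_{L^\infty(\Omega\cap B)}^p\le A_0\fint_{\Omega\cap2B}(|V|^p+|F|^p),
\]
with $A_0$ independent of $\eta$. Lemma \ref{lm:real}, with $a=r/p$ and $f$ a large multiple of $|F|^p$, together with the energy estimate, gives \eqref{eq:Pr}.

\emph{Quadratic forms.} Here \eqref{eq:lin} is linear and symmetric. The solutions with data $F,G\in\mathcal D$ satisfy $\int D\phi_F\cdot G=\int D\phi_G\cdot F$. So the range $1<r<2$ follows by duality. In particular, the orthogonal projection $\Pi$ of $L^2(\Omega;\R^n)$ onto gradients extends boundedly to $L^s$ for all $1<s<\infty$.

\emph{The case of $r$ slightly below $p$.} We use the commutator estimate of Iwaniec and Sbordone \cite{IS}. If a linear operator $S$ is bounded on $L^s(\Omega;\R^n)$ for all $1<s<\infty$, and $S\xi=0$, then
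\[
\|S(|\xi|^{-\varepsilon}\xi)\|_{s/(1-\varepsilon)}\le C\varepsilon\|\xi\|_s^{1-\varepsilon}
\]
for small $\varepsilon>0$, with $C$ locally uniform in $s$. Take $S=I-\Pi$, $\xi=D\phi$, $s=q-\varepsilon$ and $r=s/(q-1)$, so that $r'=s/(1-\varepsilon)>q$. Then $|\xi|^{-\varepsilon}\xi=D\zeta+Z$, with $\|Z\|_{r'}\le C\varepsilon\|\xi\|_s^{1-\varepsilon}$ and $\|D\zeta\|_{r'}\le C\|\xi\|_s^{1-\varepsilon}$. Testing \eqref{eq:lin} with $\zeta$ gives
\[
c\|\xi\|_s^s\le\int F\cdot D\zeta+\int\rho\,Dh^*(\xi)\cdot Z\le C\|F\|_r\|\xi\|_s^{1-\varepsilon}+C\varepsilon\|\xi\|_s^s.
\]
For small $\varepsilon$ we conclude that $\|V[F]\|_r\le C\|\xi\|_s^{q-1}\le C\|F\|_r$.
\end{proof}

We shall use \eqref{eq:Pr} in a dual form. For a vector field $Y$ on $\Omega$, let
\[
\|\dv Y\|_{-1,r}=\sup\Big\{\int_\Omega Y\cdot D\zeta:\ \zeta\in C^\infty(\R^n),\ \|D\zeta\|_{r'}\le1\Big\}.
\]

\begin{lemma}\label{lm:dual}
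Let $1<r<\infty$ and assume \eqref{eq:Pr}. If $\phi$ is Lipschitz and $V=Dh^*(D\phi)$, then $\|V\|_r\le A\|\dv(\rho V)\|_{-1,r}$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem there is $F\in L^r$ with $\dv F=\dv(\rho V)$ and $\|F\|_r=\|\dv(\rho V)\|_{-1,r}$. Let $P_j$ be the following operation: extend by zero, dilate by the factor $1-1/j$ about a fixed interior point of $\Omega$, and mollify at a much smaller scale. Then $P_jF$ and $P_j(\rho V)$ belong to $\mathcal D$ and have the same divergence. Hence
\[
V[P_jF]=V[P_j(\rho V)]\to V[\rho V]=V\qquad\text{in }L^p.
\]
Since $P_jF\to F$ in $L^r$, the claim follows from \eqref{eq:Pr} and Fatou's lemma.
\end{proof}

\section{$L^r$-estimates for optimal couplings}\label{sec:Lr}

We now show that the transport problem and its linearization have the same Calder\'on--Zygmund theory.

\begin{theorem}\label{thm:equiv}
Let $1<r<\infty$. The following are equivalent.
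\begin{enumerate}
\item[(i)] There is $C$ such that \eqref{eq:main} holds for all probability measures $\lambda,\mu$ on $\Omega$ and all optimal couplings $\pi$.
\item[(ii)] The same holds with $\lambda=m$.
\item[(iii)] There is $A$ such that \eqref{eq:Pr} holds.
\end{enumerate}
\end{theorem}

Together with Theorem \ref{thm:lin}, this gives the main result.

\begin{theorem}\label{thm:main}
Let $h$ satisfy \eqref{eq:h}, let $\Omega$ be a convex body, and let $m$ be a probability measure with continuous positive density on $\Omega$. There is $r_0\in[1,p)$, with $r_0=1$ if $h$ is a quadratic form, with the following property. For every $r_0<r<\infty$ there is $C=C(r,h,\Omega,m)$ such that
\[
\Big(\int|y-x|^r\,d\pi\Big)^{1/r}\le C\,\big(W_r(\lambda,m)+W_r(\mu,m)\big)
\]
for all probability measures $\lambda,\mu$ on $\Omega$ and every optimal coupling $\pi$ of $\lambda$ and $\mu$.
\end{theorem}

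The proof of Theorem \ref{thm:equiv} needs a version of Lemma \ref{lm:local} for marginals that are only close to Lebesgue measure. Fix $1<r<\infty$. Given $\lambda$ and $\mu$, let $\varphi,\psi,\Gamma,u$ be as in Section \ref{sec:prelim}. Let $\Gamma_\lambda$ and $u_\lambda$ be the contact set and displacement for the transport from $m$ to $\lambda$ \emph{with the cost} $|y-x|^r$. Define $\Gamma_\mu$ and $u_\mu$ in the same way. For $t>0$ put
\[
\omega_t(x)=\max\big\{|y'-x'-u(x)|:\ (x',y')\in\Gamma,\ |x'-x|\le t\big\}.
\]
For a given $M$, a ball $B=B_{M\ell}(z)$ with $z\in\Omega$ is called \emph{$\delta$-good} if $0<\ell\le\delta$ and
\begin{itemize}
\item the pairs of $\Gamma$ with an endpoint in $B$ have length at most $4\ell$;
\item the pairs of $\Gamma_\lambda\cup\Gamma_\mu$ with an endpoint in $B$ have length at most $4\delta\ell$.
\end{itemize}

\begin{lemma}\label{lm:good}
There is $c_0>0$ with the following property. For every $N\ge1$ there are $M\ge100N$ and $\delta_0>0$ such that, for all $\delta\le\delta_0$, all $\lambda,\mu$, and every $\delta$-good ball $B=B_{M\ell}(z)$:
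\begin{enumerate}
\item[(a)] if $\Gamma$ contains a pair of length $\ell$ starting at $z$, then $\int_B|u|\ge c_0\,\ell\,(M\ell)^n$;
\item[(b)] $\displaystyle\int_{\Omega\cap\frac14B}\Big(\omega_{2\delta\ell}(x)+\fint_{|b|<8N\ell}|u(x+b)-u(x)|\,db\Big)dx\le N^{-r}\ell\,(M\ell)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{lm:local} with $\Lambda=4$, $R=M-5$, and $8N$ in place of $N$. Choose $M\ge100N$ so large that it applies and $C_{8N}R^{n-\kappa}<N^{-r}M^n$. Let $c_0=2^{-n-1}c$, where $c$ is the constant in Lemma \ref{lm:local}(a).

Suppose that the conclusion fails for measures $\lambda_k,\mu_k$ and $\delta_k$-good balls $B_{M\ell_k}(z_k)$, with $\delta_k\to0$. Make the change of variables $x\mapsto(x-z_k)/\ell_k$. Subtract $\varphi_k(z_k)$ from both potentials and divide them by $\ell_k^p$. Divide all measures by $\rho(z_k)\ell_k^n$. We mark the rescaled objects with a superscript $k$.

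Along a subsequence, $\Omega^k\cap\overline{B_M}$ converges in the Hausdorff distance to a convex set $K$ with $|K_R|\ge\theta R^n$. Every point of $\Omega^k\cap B_M$ is the start of a contact pair of length at most $4$, and the end of one. So $\varphi^k$ and $\psi^k$ are uniformly bounded and uniformly Lipschitz there. Extend them with the same Lipschitz constant. We may assume that they converge uniformly on $\overline{B_M}$ to functions $\varphi,\psi$, which satisfy \eqref{eq:dual} on $K$.

Since $\rho$ is uniformly continuous and $\ell_k\to0$, the measures $m^k$ converge in $B_M$ to Lebesgue measure on $K$. So do $\lambda^k$ and $\mu^k$, because they are obtained from $m^k$ by maps whose displacements into or out of points of $B_M$ are at most $4\delta_k$. Restrict optimal couplings $\pi^k$ to the pairs with an endpoint in $B_R$, and let $\gamma$ be a weak limit. Then $\varphi,\psi,\gamma$ form a balanced configuration on $K$ with radius $R$ and range $4$. Denote its displacement by $u$.

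Let $x\in B_R$ be an interior point of $K$ at which $\varphi$ is differentiable. If $(x_k,y_k)\in\Gamma^k$ and $x_k\to x$, then every limit point of $(x_k,y_k)$ is a contact pair for $\varphi,\psi$. By \eqref{eq:u}, $y_k\to x+u(x)$. It follows that $u^k\to u$ a.e.\ in $B_R$, and that $\omega^k_{2\delta_k}\to0$ a.e.\ in $K_R$. These functions are uniformly bounded on the sets over which they are integrated. Also, contact pairs of length $1$ starting at the origin converge, along a subsequence, to such a pair. By dominated convergence and Lemma \ref{lm:local}, both (a) and (b) hold for large $k$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
Clearly (i) implies (ii). If (ii) holds, then in Lemma \ref{lm:linearize} we have $\|u_t/t\|_r\le C\|F\|_r$, and (iii) follows by weak lower semicontinuity.

Assume (iii). We prove (i) in five steps:
\begin{enumerate}
\item the transport and the data are bounded by slowly varying functions $g$ and $e$;
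\item Lemma \ref{lm:good}(a) bounds $\|g\|_r$ in terms of $\|u\|_r$;
\item Lemma \ref{lm:good}(b) shows that $u$ is, on average, almost constant at the scale $Ng$;
\item it follows that $\dv(\rho u)$ is small compared with $g$;
\item Lemma \ref{lm:dual} closes the estimate.
\end{enumerate}
Let $N\ge12$ be a number to be chosen. Take $M$ and $\delta<1$ from Lemma \ref{lm:good}, with $\delta$ so small that $M\delta\le\diam\Omega$ and
\begin{equation}\label{eq:rho}
|\rho(x)-\rho(x')|\le N^{-r}\qquad\text{when }|x-x'|\le2M\delta.
\end{equation}
Below, $C$ is independent of $N$, $M$ and $\delta$, while $C_N$ may depend on them.

\medskip
\emph{Step 1.} Let $W=W_r(\lambda,m)+W_r(\mu,m)$, which we may assume positive. Define
\[
d=d_{\Gamma,M},\qquad e=W+\max\{d_{\Gamma_\lambda,M/\delta},\,d_{\Gamma_\mu,M/\delta}\},\qquad g=\max\{d,e\}.
\]
Then $g$ is positive and $1/M$-Lipschitz, and $e$ is $\delta/M$-Lipschitz. By \eqref{eq:crude} for the cost $|y-x|^r$ and H\"older's inequality, a pair of $\Gamma_\lambda$ of length $\ell$ starting at $z$ satisfies $\ell^{n+r}\le C\int_{B_\ell(z)}|u_\lambda|^r$. The same holds for $\Gamma_\mu$. Lemma \ref{lm:peaks} therefore gives
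\begin{equation}\label{eq:e}
\|e\|_r\le C_NW.
\end{equation}

We claim that $\max g\le\delta$ if $W\le W_0$, for some $W_0>0$ independent of $\lambda,\mu$. Let $\bar e=\max e$. Since $e$ is $1$-Lipschitz, \eqref{eq:e} shows that $\bar e\to0$ uniformly as $W\to0$. The coupling $(\id+u_\lambda,\id+u_\mu)_\#m$ shows that $\int h\,d\pi\le C\bar e^{\,p}$. Suppose a pair of $\Gamma$ has length $\ell\ge2c_*^{-2}\bar e$. By Lemma \ref{lm:mono}(i), there is a ball $B'$ of radius $c_*^2\ell$, centered in $\Omega$, such that all contact pairs starting in $B'$ have length at least $c_*\ell$. Since $\lambda(B')\ge m(\frac12B')\ge c\ell^n$, we get $\ell^{n+p}\le C\bar e^{\,p}$. This proves the claim.

For $W\ge W_0$, estimate \eqref{eq:main} is trivial because $\Omega$ is bounded. So we assume from now on that $g\le\delta$.

Let $z\in\Omega$, $\ell>0$ with $d(z)\le\ell\le\delta$, and $B=B_{M\ell}(z)$. According to whether $e(z)\le\delta\ell$ or not, \eqref{eq:majorant} and the Lipschitz bounds give the alternative
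\begin{equation}\label{eq:alt}
\begin{aligned}
&\text{either $B$ is $\delta$-good and $e\le2\delta\ell$ in $\Omega\cap B$,}\\
&\text{or $e\ge\delta\ell/2$ in $\Omega\cap\tfrac12B$.}
\end{aligned}
\end{equation}

\medskip
\emph{Step 2.} Let $(z,y)$ be a peak of $d$, with length $\ell$, and let $B=B_{M\ell}(z)$. In the first case of \eqref{eq:alt}, Lemma \ref{lm:good}(a) and H\"older's inequality give $\ell^r|B|\le C\int_B|u|^r$. In the second case, $\ell^r|\Omega\cap B|\le C_N\int_{\Omega\cap B}e^r$. By Lemma \ref{lm:peaks},
\begin{equation}\label{eq:g}
\|g\|_r\le C\|u\|_r+C_N\|e\|_r.
\end{equation}
It is essential that the first constant does not depend on $M$.

\medskip
\emph{Step 3.} For $x\in\Omega$ define
\[
\Xi(x)=\omega_{e(x)}(x)+\fint_{|b|<4Ng(x)}|u(x+b)-u(x)|\,db.
\]
By \eqref{eq:majorant}, $\Xi\le Cg$. Use Vitali's lemma to choose balls $B^j=B_{M\ell_j}(z_j)$, with $z_j\in\Omega$ and $\ell_j=g(z_j)$, such that the $\frac14B^j$ cover $\Omega$ and the $\frac1{20}B^j$ are disjoint. In $\Omega\cap\frac14B^j$ we have $\frac34\ell_j\le g\le\frac54\ell_j$. In the first case of \eqref{eq:alt}, Lemma \ref{lm:good}(b) and \eqref{eq:density} give
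\[
\int_{\Omega\cap\frac14B^j}g^{r-1}\Xi\le CN^{-r}\ell_j^r(M\ell_j)^n\le CN^{-r}\int_{\Omega\cap\frac1{20}B^j}g^r.
\]
In the second case the left side is at most $C_N\int_{\Omega\cap\frac1{20}B^j}e^r$. Summing over $j$,
\begin{equation}\label{eq:Xi}
\|\Xi\|_r^r\le C\int_\Omega g^{r-1}\Xi\le CN^{-r}\|g\|_r^r+C_N\|e\|_r^r.
\end{equation}

\medskip
\emph{Step 4.} Let $Y=\rho u$, extended by zero. We claim that
\begin{equation}\label{eq:div}
\|\dv Y\|_{-1,r}\le CN^{-1}\|g\|_r+C_N\|e\|_r.
\end{equation}
Let $\zeta$ be smooth with $\|D\zeta\|_{r'}\le1$. Replacing it outside $\Omega$ by a Sobolev extension, we may assume that $\|D\zeta\|_{L^{r'}(\R^n)}\le C$.

Choose finitely many balls $B_i=B_{\sigma_i}(x_i)$, with $x_i\in\Omega$, $g_i=g(x_i)$ and $\sigma_i=Ng_i$, such that the $\frac12B_i$ cover $\Omega$ and the $\frac1{10}B_i$ are disjoint. The function $Ng$ is $\frac1{100}$-Lipschitz. Hence $g_i/2\le g\le2g_i$ in $\Omega\cap5B_i$, and the balls $5B_i$ have bounded overlap. Moreover $B_j\subset5B_i$, with comparable radii, whenever $B_j$ meets $2B_i$. Take $\chi_i\in C_c^\infty(B_i)$ with $0\le\chi_i\le1$, $\sum\chi_i=1$ on $\Omega$, and $\sigma_i|D\chi_i|+\sigma_i^2|D^2\chi_i|\le C$. Set
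\[
\zeta_i=\fint_{B_i}\zeta,\qquad\tilde\zeta=\sum_i\chi_i\zeta_i,\qquad a_i=\fint_{5B_i}|D\zeta|.
\]
By Poincar\'e's inequality,
\begin{equation}\label{eq:zeta}
|D\tilde\zeta|+\sigma_i|D^2\tilde\zeta|\le Ca_i\qquad\text{in }\Omega\cap2B_i.
\end{equation}

We first test with $\zeta-\tilde\zeta$. Let $Y_i=\fint_{B_i}Y$. Each $\chi_i(\zeta-\zeta_i)$ has compact support, so
\begin{align*}
\Big|\int Y\cdot D(\zeta-\tilde\zeta)\Big|&=\Big|\sum_i\int_{B_i}(Y-Y_i)\cdot D\big(\chi_i(\zeta-\zeta_i)\big)\Big|\\
&\le C\Big(\sum_i\int_{B_i}|Y-Y_i|^r\Big)^{1/r}.
\end{align*}
For $x\in\Omega\cap B_i$ and $x'\in B_i$, \eqref{eq:rho} gives
\[
|Y(x)-Y(x')|\le C|u(x)-u(x')|+CN^{-r}g_i.
\]
Also $B_i\subset B_{4Ng(x)}(x)$, and $|Y|\le Cg_i$ in $B_i$. Since $Y$ vanishes outside $\Omega$,
\begin{align*}
\int_{B_i}|Y-Y_i|^r&\le Cg_i^{r-1}\int_{\Omega\cap B_i}\fint_{B_i}|Y(x)-Y(x')|\,dx'\,dx\\
&\le C\int_{\Omega\cap B_i}\big(g^{r-1}\Xi+N^{-r}g^r\big).
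\end{align*}
By \eqref{eq:Xi}, the contribution of $\zeta-\tilde\zeta$ is bounded by the right side of \eqref{eq:div}.

Next we test with $\tilde\zeta$. By the gluing lemma, there is a probability measure $\Theta$ on quadruples $(x,x',y',y)$ under which $x$ and $y$ have law $m$, the pair $(x',y')$ has law $\pi$, and
\[
x'=x+u_\lambda(x),\qquad y'=y+u_\mu(y).
\]
By \eqref{eq:majorant}, $\Theta$-almost everywhere,
\begin{gather*}
|x'-x|\le e(x),\qquad|y'-x'|\le g(x')\le2g(x),\\
|y-y'|\le2e(y')\le2e(x)+g(x)/N.
\end{gather*}
Consequently
\[
|y-x|\le6g(x),\qquad|y-x-u(x)|\le\Xi(x)+3e(x)+g(x)/N.
\]
If $x\in B_i$, the segment from $x$ to $y$ lies in $\Omega\cap2B_i$, because $N\ge12$. Taylor's formula and \eqref{eq:zeta} then give
\[
|\tilde\zeta(y)-\tilde\zeta(x)-D\tilde\zeta(x)\cdot u(x)|\le Ca_i\,(\Xi+e+g/N)(x).
\]
Since $x$ and $y$ have the same law, $\int(\tilde\zeta(y)-\tilde\zeta(x))\,d\Theta=0$. Therefore
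\[
\Big|\int Y\cdot D\tilde\zeta\Big|\le C\sum_ia_i\int_{\Omega\cap B_i}(\Xi+e+g/N)\le C\|\Xi+e+g/N\|_r.
\]
Another application of \eqref{eq:Xi} proves \eqref{eq:div}.

\medskip
\emph{Step 5.} Recall that $u=Dh^*(D\varphi)$ with $\varphi$ Lipschitz. Combining \eqref{eq:g}, Lemma \ref{lm:dual} and \eqref{eq:div},
\[
\|g\|_r\le CAN^{-1}\|g\|_r+(1+A)\,C_N\|e\|_r.
\]
Fix $N$ so that $CAN^{-1}\le1/2$. From now on constants may depend on this $N$. By \eqref{eq:e},
\begin{equation}\label{eq:final}
\|g\|_r\le CW.
\end{equation}
Finally, $g(x+u_\lambda(x))\le2g(x)$ a.e., and so
\[
\int|y-x|^r\,d\pi\le\int g^r\,d\lambda\le2^r\int g^r\,dm\le CW^r.\qedhere
\]
\end{proof}

\begin{remark}\label{rm:ends}
For $h(z)=|z|^2/2$ and constant $\rho$, estimate \eqref{eq:main} is false at both $r=1$ and $r=\infty$, even with $\lambda=m$. Indeed, the proof that (ii) implies (iii) is valid for these exponents. By symmetry of $\Pi$, either estimate would give $\|\Pi F\|_1\le C\|F\|_1$ on $\mathcal D$. Let $F$ converge to a constant vector times a Dirac mass at an interior point. Up to a harmonic field, the limit of $\Pi F$ consists of second derivatives of the Newtonian kernel, which are not integrable.
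\end{remark}

\begin{remark}
We do not determine the best $r_0$ for non quadratic $h$. By Theorem \ref{thm:equiv}, this is a question about \eqref{eq:lin} alone. For the Dirichlet problem for the $q$-Laplacian with $q\ne2$, estimates of the form \eqref{eq:Pr} are known to fail for some exponents below the natural one \cite{Sch}.
\end{remark}

\section{Application to polar factorization and random matching}\label{sec:appl}

We begin with the nonlinear counterpart of the $L^r$-bounds for the Helmholtz decomposition.

\begin{corollary}
Let $S:\Omega\to\Omega$ be a Borel map. Let $D\Phi$, with $\Phi$ convex, be the Brenier map from $m$ to $S_\#m$. Then, for $1<r<\infty$,
\[
\|D\Phi-\id\|_r\le C\,\|S-\id\|_r,\qquad C=C(r,\Omega,m).
\]
If $S=D\Phi\circ s$ with $s$ preserving $m$, then also $\|s-\id\|_r\le C\|S-\id\|_r$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} with $h(z)=|z|^2/2$, $\lambda=m$ and $\mu=S_\#m$, noting that $W_r(\mu,m)\le C\|S-\id\|_r$. For the last assertion, write $s-\id=(S-\id)-(D\Phi-\id)\circ s$.
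\end{proof}

At the endpoint $r=\infty$, the estimate holds with an arbitrarily small loss in the exponent.

\begin{corollary}
For every $\varepsilon\in(0,1)$ there is $C_\varepsilon$ such that every optimal coupling satisfies
\[
\max_{(x,y)\in\spt\pi}|y-x|\le C_\varepsilon\big(W_\infty(\lambda,m)+W_\infty(\mu,m)\big)^{1-\varepsilon}.
\]
\end{corollary}

\begin{proof}
Let $r\ge p$. The function $g$ in \eqref{eq:final} is $1$-Lipschitz, so $(\max g)^{n+r}\le C\|g\|_r^r\le CW^r$ when $0<W\le W_0$. The other cases are trivial. Now take $r$ large and use $W_r\le W_\infty$.
\end{proof}

For the last application, let $N\ge2$, and let $X_1,\dots,X_N,Y_1,\dots,Y_N$ be independent uniform points in $[0,1]^n$. Put
\[
\mathcal C_N=\min_\sigma\frac1N\sum_{i=1}^Nh(Y_{\sigma(i)}-X_i),\qquad
\eta_N=\begin{cases}\sqrt{(\log N)/N}&\text{if }n=2,\\ N^{-1/n}&\text{if }n\ge3,\end{cases}
\]
where $\sigma$ runs over the permutations. Let $m$ be the uniform measure and $\lambda_N$ the empirical measure of the $X_i$. It is known that
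\begin{equation}\label{eq:AKT}
\mathbb E\,W_r^r(\lambda_N,m)\le C_r\,\eta_N^r\qquad\text{for all }1\le r<\infty,
\end{equation}
and that $\eta_N$ is the true order of the optimal mean edge length; see \cite{AKT,Le,GTr}.

\begin{corollary}\label{cor:matching}
Let $n\ge2$, let $h$ satisfy \eqref{eq:h} with any $p>1$, and let $\sigma$ be an optimal permutation. For every $0<r<\infty$,
\[
\mathbb E\,\frac1N\sum_{i=1}^N|Y_{\sigma(i)}-X_i|^r\le C\,\eta_N^r,\qquad C=C(n,h,r).
\]
Moreover $\Var(\mathcal C_N)\le CN^{-1}\eta_N^{2p-2}$.
\end{corollary}

\begin{proof}
An optimal permutation induces an optimal coupling of the two empirical measures. For $r\ge p$ the first bound follows from Theorem \ref{thm:main} and \eqref{eq:AKT}. For smaller $r$ it follows by H\"older's inequality.

The variance bound is deduced from it by the argument that \cite{GKT} attributes to D'Achille, Mattesini and Trevisan. As a function of the $2N$ points, $\mathcal C_N$ is a minimum of finitely many $C^1$ functions. Hence, almost everywhere,
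\[
|D\mathcal C_N|^2=\frac2{N^2}\sum_i|Dh(Y_{\sigma(i)}-X_i)|^2\le\frac C{N^2}\sum_i|Y_{\sigma(i)}-X_i|^{2p-2}.
\]
The Poincar\'e constant of the unit cube does not depend on its dimension. So the first bound with $r=2p-2$ gives the result.
\end{proof}

In the normalization of \cite{GKT}, where $N=L^n$ and lengths are multiplied by $L$, Corollary \ref{cor:matching} says for $n\ge3$ that all moments of the displacement are bounded and that the variance of the cost is $O(L^{2-n})$. The corresponding bounds on the torus in \cite[Theorems 1.1 and 1.2]{GKT} require $p\ge2$ and contain powers of $\log L$.

\section{Appendix}\label{sec:app}

The following lemma was used in Section \ref{sec:lin}. It is a form of the method of Caffarelli and Peral \cite{CP}, and the proof is the stopping time argument of \cite{AM}.

\begin{lemma}\label{lm:real}
Given $a>1$ and $A_0\ge1$, there is $\eta=\eta(n,p,a,A_0)>0$ with the following property. Let $V\in L^p(\Omega;\R^n)$, $H=|V|^p$, $0\le f\in L^a(\Omega)$ and $R_0>0$. Suppose that for every ball $B$ centered in $\Omega$, of radius at most $R_0$, there is a field $V_B$ with
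\[
\|V_B\|^p_{L^\infty(\Omega\cap B)}\le A_0\fint_{\Omega\cap2B}(H+f),\qquad
\fint_{\Omega\cap B}|V-V_B|^p\le\eta\fint_{\Omega\cap2B}(H+f).
\]
Then $\|H\|_a\le C(\|H\|_1+\|f\|_a)$, with $C=C(p,a,A_0,R_0,\Omega)$.
\end{lemma}

\begin{proof}
Let $E=H+f$. Let $t_0\le C\|E\|_1$ be the supremum of the averages of $E$ over $\Omega\cap B_R(x)$, for $x\in\Omega$ and $R\ge R_0/5$. Fix $t>t_0$. For a.e.\ $x$ with $E(x)>t$ there is a largest radius, smaller than $R_0/5$, for which the average around $x$ equals $t$. Choose disjoint balls $B_i$ of this kind such that the $5B_i$ cover almost all of $\{E>t\}$.

The average of $E$ over $\Omega\cap10B_i$ is at most $t$. Put $A_1=2^pA_0$. Then $|V|\le2|V-V_{5B_i}|$ a.e.\ on $5B_i\cap\{H>A_1t\}$. Also
\[
t\,|\Omega\cap B_i|\le2\int_{\Omega\cap B_i\cap\{E>t/2\}}E.
\]
Using \eqref{eq:density}, we obtain
\[
\int_{\{H>A_1t\}}H\le C\eta\,t\sum_i|\Omega\cap B_i|\le C\eta\Big(\int_{\{H>t/4\}}H+\int_{\{f>t/4\}}f\Big),
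\]
with $C=C(n,p)$. Multiply by $(a-1)t^{a-2}$ and integrate over $t_0<t<j/A_1$. With $H_j=\min\{H,j\}$, this gives
\[
A_1^{1-a}\int HH_j^{a-1}\le t_0^{a-1}\int H+4^{a-1}C\eta\Big(\int HH_j^{a-1}+\int f^a\Big).
\]
For small $\eta$, the term $\int HH_j^{a-1}$ on the right can be absorbed. Letting $j\to\infty$ completes the proof.
\end{proof}

\end{document}
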